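\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\W}{\mathcal W}
\newcommand{\one}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[Critical Scattering for the Klein--Gordon Equation]{Scattering for the Cubic Klein--Gordon Equation in the Critical Sobolev Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Nonlinear Klein--Gordon equation, critical regularity, global well-posedness, scattering, light cones}

\begin{abstract}
The defocusing cubic Klein--Gordon equation in three space dimensions is considered in the critical space $H^{1/2}\times H^{-1/2}$. Every datum in this space is shown to generate a global solution that scatters in both time directions. No smallness, symmetry or a priori bound is assumed. Consequently the scattering operator is a homeomorphism of the entire Lorentz-invariant phase space. The proof uses a high-low frequency splitting, together with linear estimates in which sources and solutions are measured on light cones.
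\end{abstract}
\maketitle

\section{Introduction}

The simplest model of a massive, self-interacting, relativistic field is the equation
\begin{equation}\label{kg}
u_{tt}-\Delta u+u+u^3=0,\qquad u:\R\times\R^3\to\R .
\end{equation}
The interaction is repulsive, so a disturbance of any size is expected to spread out and eventually behave like a free wave. The natural setting for this question is
\[
\HH=H^{1/2}(\R^3)\times H^{-1/2}(\R^3).
\]
This is the one-particle space of the free field, on which the Poincar\'e group acts by isometries. The index $\frac12$ is also the scaling exponent of the massless equation, which governs high frequencies and is ill-posed below that index \cite{CCT}. Local solutions of \eqref{kg} in $\HH$, and global ones for small data, come from Strichartz's inequality \cite{St}. For large data the difficulty is that the energy is in general infinite, and no known conservation law controls the norm of $\HH$.

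For smoother data the theory is classical. J\"orgens \cite{J} obtained global solutions using the flux of energy through light cones. Segal conjectured that the scattering operator exists for large data, and Morawetz and Strauss \cite{MS} proved this in a class of regular, decaying solutions. Scattering in the energy space is due to Brenner \cite{Br} (see also \cite{BZ,GV}).

Much less is known below the energy space. Global solutions for $s$ near $1$ were constructed in $H^s\times H^{s-1}$ in \cite{MZF}. For powers $3<p<5$, scattering was proved by Roy \cite{R2} for radial data and by Kwon and Roy \cite{KR} for general data. In the latter result, $s$ must approach $1$ as the data grow. For the massless cubic equation, Bourgain's truncation method \cite{Bo} gives global existence for $s>\frac34$ \cite{GP,KPV}, and Roy \cite{R1} reached $s>\frac{13}{18}$. Dodson \cite{D} proved scattering at $s=\frac12$ for radial data. Without symmetry, even the range $s>\frac12$ is put forward as an expectation in the recent work of Su and Zhao \cite{SZ} on the Schr\"odinger equation. The nonradial critical theory for $3<p<5$ in \cite{DLMM} assumes that the critical norm stays bounded.

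Here global existence and scattering are proved for \eqref{kg} in all of $\HH$. The earlier work closest in method is that of Chen, Shen, Su, Wu and Zhao \cite{CSSWZ} on the radial cubic Schr\"odinger equation, and two ideas are taken from it. First, square summability makes the energy below frequency $N$ smaller than $N$ by a logarithm, for suitable $N$. Second, this small gain offsets a polynomial loss, provided one has a nonlinear approximation that decays exponentially across frequency bands of fixed width. Their construction of the approximation depends on the reduction to one dimension. The main task here is to obtain such decay without symmetry and over an infinite time, during which the mass cannot be neglected.

The plan of the paper is the following. Section \ref{s2} reformulates the problem and states the results. Section \ref{s3} develops the linear theory on light cones, and Section \ref{s4} deduces the decay in frequency. The theorems are proved in Section \ref{s5}. Section \ref{s6} contains brief closing comments.

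\section{Reformulation of the Problem and the Main Results}\label{s2}

\subsection{The Forced Equation}
Write $z=(t,x)$, with dual variable $\zeta=(\tau,\xi)$, and let $\|\cdot\|_q$ be the norm of $L^q(\R^4)$. Put $\omega=\sqrt{1-\Delta}$ and $u[t]=(u(t),u_t(t))$. The free solution with data $\phi\in\HH$ is denoted by $\mathcal S\phi$. The retarded fundamental solution of $\partial_t^2-\Delta+1$ is $G=G_0+G_1$, where
\[
G_0=\frac{\delta(t-|x|)}{4\pi|x|},\qquad
G_1=-\frac{\mathsf J_1(\sqrt q)}{4\pi\sqrt q}\one_{t>|x|},\qquad q=t^2-|x|^2,
\]
and $\mathsf J_1$ is the Bessel function. A kernel and its convolution operator are given the same name.

The following linear estimates are standard (see \cite{St,GV} and \cite[Section 3]{KR}):
\begin{gather}
\|e^{\pm it\omega}\phi\|_{L^q_tL^r_x}\lesssim\|\phi\|_{H^{2/q}}
\quad(\tfrac1q+\tfrac1r=\tfrac12,\ q>2),\qquad \|G_0F\|_4\lesssim\|F\|_{4/3},\label{str}\\
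\|GF\|_4+\|GF\|_{10/3}+\sup_t\|GF[t]\|_\HH\lesssim\min\big(\|F\|_{4/3},\|F\|_{L^1_tH^{-1/2}_x}\big).\label{inh}
\end{gather}
If the spatial frequencies are at most $6N$, where $N\ge2$, then also
\begin{equation}\label{disp}
\|e^{it\omega}\phi\|_{L^8_x}\le N^C\jb t^{-9/8}\|\phi\|_{L^{8/7}_x},\qquad
\|GF\|_{L_t^{8/3}L^8_x}\le N^C\min\big(\|F\|_{4/3},\|F\|_{L^1_tL^2_x}\big).
\end{equation}

Since frequency cutoffs in time will be used, it is convenient to replace the data by a force and to study
\begin{equation}\label{forced}
u=G(f-u^3)\quad\text{on }\R^4 .
\end{equation}
For real $f\in C_c^\infty$ this equation has a solution in $L^4(\R^4)$. Indeed, there is a global smooth solution vanishing in the remote past \cite{J}. Solutions of \eqref{kg} with smooth, compactly supported data are bounded in $L^2_x$ and are $O(t^{-3/2})$ uniformly in $x$ \cite{MS}.

The usual \emph{stability property} follows from \eqref{inh} on dividing time into intervals where the $L^4$ norms are small. If $u_i=w_i-Gu_i^3$ and $\|u_i\|_4\le A$, then $\|u_1-u_2\|_4\le C(A)\|w_1-w_2\|_4$. Moreover, given $u_1$, a solution $u_2$ near $u_1$ exists for every $w_2$ near $w_1$ in $L^4$. The same holds on any time interval.

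\subsection{Notation and Statements}
The \emph{spectrum} of a function is the support of its space-time Fourier transform. For dyadic $M$, let $P_M$ be a standard smooth cutoff with radial symbol equal to $1$ for $|\zeta|\le M$ and to $0$ for $|\zeta|\ge2M$. Set $Q_M=1-P_M$ and $\Delta_M=P_M-P_{M/2}$, with $\Delta_1=P_1$. We write $\jb y=\max(1,|y|)$. The constants $c$, $C$ and those implied by $\lesssim$ are absolute unless a dependence is shown. The Hardy--Littlewood maximal operator on $\R^3$ is $\mathcal M$.

\begin{theorem}\label{T1}
For every real $\phi\in\HH$, equation \eqref{kg} has a unique global solution with $u[0]=\phi$, $u[\cdot]\in C(\R;\HH)$ and $u\in L^4(\R^4)$. It depends continuously on $\phi$, and there are $\phi_\pm\in\HH$ such that
\[
\lim_{t\to\pm\infty}\|u[t]-\mathcal S\phi_\pm[t]\|_\HH=0 .
\]
If $\phi\in H^s\times H^{s-1}$ with $\frac12<s<1$, the solution is bounded and scatters in that space.
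\end{theorem}

\begin{theorem}\label{T2}
The maps $\phi\mapsto\phi_\pm$ are homeomorphisms of $\HH$ onto itself. Hence so is the scattering operator $\phi_-\mapsto\phi_+$.
\end{theorem}

Both theorems will be derived from the next one.

\begin{theorem}\label{T3}
For every real $f\in L^1_tH^{-1/2}_x$, equation \eqref{forced} has a solution $u\in L^4(\R^4)$.
\end{theorem}

\section{Linear Theory on Light Cones}\label{s3}

Fix a unit of frequency $L\ge10$ and a frequency $\lambda=nL$ with $n\ge1$. For a backward cone $\Sigma=\{t=t_0-|x-x_0|\}$, let $g_\Sigma$ be the restriction of $g$ to $\Sigma$, regarded as a function of $x$. The spaces $L^q(\Sigma)$ are taken with the measure $dx/L$. With suprema over all backward cones, define
\begin{gather*}
[g]_q=\sup\|g\|_{L^q(\Sigma)},\qquad [g]_*=[g]_1+[g]_{4/3},\qquad [g]_\circ=\sup\|g\|_{L^4(\Sigma)+L^{12}(\Sigma)},\\
[g]_\nabla=\sup\big(\|g\|_{L^2(\Sigma)}+\|\nabla(g_\Sigma)\|_{L^2(\Sigma)}\big).
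\end{gather*}
For $E\ge10$, let $\W$ be the set of functions $v$ such that $\int(|v|^2+|v|^4)\,dx\le E$ on every forward and every backward cone, and put $\|g\|_\W=\sup_{v\in\W}\|vg\|_2$. All these norms are translation invariant, so convolution with an integrable kernel is bounded on them. Likewise, convolution with a kernel of mass $O(1)$ maps $\W$ into a bounded multiple of $\W$.

The \emph{depth} of a point below $\Sigma$ is $d=t_0-t-|x-x_0|$. Sources with $d<0$ do not influence $\Sigma$. For $J\ge2$, a \emph{$J$-strip} is a set on which $d$ ranges over an interval of length $J/\lambda$. This notion is unchanged when $\Sigma$ is translated in time. For $D=2^j/\lambda$ with $j\ge1$, put $F_D=F\one_{D\le d<2D}$, and put $F_{1/\lambda}=F\one_{0\le d<2/\lambda}$. If $F$ is supported in a $J$-strip, then
\begin{equation}\label{blocks}
\|F_D\|_q^q\lesssim LD\,b_D\,[F]_q^q,\qquad b_D=\min\Big(1,\frac J{\lambda D}\Big),\qquad\sum_Db_D^{1/2}\lesssim\log J .
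\end{equation}

Choose a real $p_2\in C_c^\infty(0,1)$ with $\hat p_2\ne0$ on $[-4,4]$, and set $p_1=p_2'$, $p=p_2''$ and $p_\lambda(t)=\lambda p(\lambda t)$. Define the causal kernels
\[
K=p_\lambda*_tG=K_0+K_1,\qquad K_i=p_\lambda*_tG_i .
\]
Let $\psi$ be smooth, equal to $1$ for $\frac12\le|\tau|\le2$ and supported in $\frac14\le|\tau|\le4$. The multiplier $\tilde P$ with symbol $(\psi/\hat p)(\tau/\lambda)$ is an average of time translations of mass $O(1)$, and $\tilde PK=\psi(D_t/\lambda)G$. In the lemmas below, truncation and mollification allow us to assume that sources and weights are bounded, compactly supported and, where needed, smooth.

\subsection{Basic Estimates}

\begin{lemma}\label{Lker}
For $\rho\ge1$,
\[
\big\||K_1|*|F|\big\|_\infty\lesssim n^{-1}[F]_1,\qquad
\big\|(|K|\one_{t\ge\rho\lambda})*|F|\big\|_\infty\lesssim n^{-1}\rho^{-1/2}[F]_1 .
\]
\end{lemma}

\begin{proof}
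Put $y=\lambda(t-|x|)\ge0$ and $\varrho=\jb{t/\lambda}$, so that $q\sim ty/\lambda$. Inside the cone, the asymptotics of Bessel functions give $|G_1|\lesssim\jb q^{-3/4}$ and $|\partial_t^2G_1|\lesssim\jb t^2\jb q^{-7/4}$. Use the first bound for $y\le2\varrho$. For $y>2\varrho$, integrate by parts twice and use the second. The result is
\[
|K_1|\lesssim\varrho^{-3/4}\jb y^{-3/4}\jb{y/\varrho}^{-1}.
\]
The kernel $K_0=\lambda p(y)/(4\pi|x|)$ obeys the same bound when $t\ge\lambda$. The right side has integral $O(\varrho^{-1/2})$ in $y$, and in the convolution each level set of $y$ is a backward cone. Sum over dyadic ranges of $\varrho$.
\end{proof}

The next proof uses the analytic family behind Strichartz's inequality \cite{St}, with different endpoint estimates.

\begin{lemma}\label{Lint}
One has
\begin{align}
\|K_0F\|_4&\lesssim[F]_{4/3}^{2/3}\|F\|_{4/3}^{1/3},\label{i1}\\
\|K_0F\|_{L^4(\Sigma)}&\lesssim(n^{-1}\log J)^{1/2}[F]_{4/3}&&\text{if $F$ is supported in a $J$-strip},\label{i2}\\
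\|vK(v'F)\|_2&\lesssim(E/\lambda)^{1/2}\|F\|_2&&\text{if $v,v'\in\W$ and $E\le\lambda$}.\label{i3}
\end{align}
\end{lemma}

\begin{proof}
Let $\mathcal R_s$ be the Riesz kernel \cite{Ri} with symbol $(|\xi|^2-(\tau-i0)^2)^{-s}$. Then $\mathcal R_1=G_0$, and away from the origin
\[
\mathcal R_s=c(s)\,\chi_+^{s-2}(q)\one_{t>0},\qquad c(s)=\frac{2^{1-2s}}{\pi\Gamma(s)},\qquad\chi_+^a(q)=\frac{q_+^a}{\Gamma(a+1)} .
\]
Put $T_s=p_\lambda*_t\mathcal R_s$ for $0\le\operatorname{Re}s\le2$. Factors $e^{C|\operatorname{Im}s|}$ are harmless and will be omitted. The kernel $e^{-t}\mathcal R_s$ has a bounded symbol, so $\mathcal R_s$ is locally bounded on $L^2$ throughout the strip. This justifies the use of the three lines theorem below.

For $\operatorname{Re}s=2$, two integrations by parts give $|T_s|\lesssim\jb{\lambda(t-|x|)}^{-2}$. Therefore
\begin{equation}\label{end2}
\big\||T_s|*|F|\big\|_\infty\lesssim n^{-1}[F]_1 .
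\end{equation}
For $\operatorname{Re}s=0$, $T_s$ is bounded on $L^2(\R^4)$. We claim that, for $F$ supported in a $J$-strip, also
\begin{equation}\label{end0}
\|T_sF\|_{L^2(\Sigma)}\lesssim(\log J)[F]_2 .
\end{equation}
Place the vertex at the origin, and let $H$ be supported in $d\ge D>0$. For a source point $z'=(t',x')$ put $q'=q(z')$ and $(T,X)=(-t',x')/q'$. Then $0<T\le1/D$ and $dz'=q'^4\,dT\,dX$. If $z=(-r,r\nu)\in\Sigma$ with $|\nu|=1$, and $\varsigma=1/(2r)$, then
\[
q(z-z')=2rq'(\varsigma-T+\nu\cdot X).
\]
By analytic continuation from large $\operatorname{Re}s$,
\[
\mathcal R_sH(z)=c(s)(2r)^{s-2}\iint\chi_+^{s-2}(\varsigma-T+\nu\cdot X)\,q'^{\,s+2}H\,dX\,dT .
\]
Here $r^{-2}|dr|=2|d\varsigma|$, and the Fourier transform of $\chi_+^{s-2}$ at frequency $k$ is $O(|k|)$. For fixed $T$, apply Plancherel's theorem in $\varsigma$ and then in $X$, using the polar coordinates $k\nu$. This gives
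\[
L^{1/2}\|\mathcal R_sH\|_{L^2(\Sigma)}\lesssim\int_0^{1/D}\|q'^2H\|_{L^2(dX)}\,dT\le D^{-1/2}\|H\|_2 .
\]
Taking $H=p_\lambda*_tF_D$ yields $\|T_sF_D\|_{L^2(\Sigma)}\lesssim(LD)^{-1/2}\|F_D\|_2$ for $D\ge2/\lambda$. The same bound holds for $D=1/\lambda$, because $\|p_\lambda\|_{L^2}\lesssim\lambda^{1/2}$. Now \eqref{blocks} gives \eqref{end0}.

Applying the three lines theorem to $T_s(|F|^{(2+s)/3}\operatorname{sgn}F)$ proves \eqref{i1} and \eqref{i2}. For \eqref{i3}, consider $|v|^sT_s|v'|^s$ on $L^2$. Its norm is $O(1)$ for $\operatorname{Re}s=0$. For $\operatorname{Re}s=2$, the Cauchy--Schwarz inequality bounds its norm by
\[
\Big(\sup_{z'}\int|T_s(z-z')||v(z)|^4dz\cdot\sup_z\int|T_s(z-z')||v'(z')|^4dz'\Big)^{1/2}\lesssim E/\lambda ,
\]
where \eqref{end2} and its time reversal were used. This proves \eqref{i3} for $K_0$. The same Cauchy--Schwarz argument, with squares in place of fourth powers and Lemma \ref{Lker}, bounds the norm of $vK_1v'$ by $CE/\lambda$.
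\end{proof}

For dyadic $M\ge E$ put $\gamma_M=(E/M)^{1/4}$ and
\[
\|g\|_{(M)}=\|g\|_4+M^{1/6}\|g\|_{L^6_tL^3_x}+\gamma_M^{-1}\|g\|_\W .
\]

\begin{lemma}\label{Lglob}
For $v\in\W$ one has $\|\Delta_MG(vF)\|_{(M)}\lesssim\gamma_M\|F\|_2$. Also,
\[
\|\Delta_MGF\|_{(M)}\lesssim\min\big(\|F\|_{4/3},\ M^{1/6}\|F\|_{L_t^{3/2}L_x^{6/5}},\ M^{-1/2}\|F\|_{L^1_tL^2_x}\big).
\]
\end{lemma}

\begin{proof}
Split $\Delta_M$ smoothly into a part where $|\tau|\sim|\xi|\sim M$ and a part where $\big||\tau|-|\xi|\big|\sim M$. Applied to $G$, the second part has a kernel $O(M^2\jb{Mz}^{-10})$. Elements of $\W$ have $L^4$ norm $O(\gamma_M)$ on cubes of side $1/M$. So all the bounds for this part follow from H\"older's and Young's inequalities, after rescaling to $M=1$.

For the first part, \eqref{i3} with $\lambda=M$ gives the bound from $vL^2$ to $\|\cdot\|_\W$. Subtracting the corresponding bound for the advanced kernel and using the $TT^*$ argument, we find
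\[
\|v\,\omega^{-1/2}e^{\pm it\omega}\phi\|_2\lesssim\gamma_M\|\phi\|_{L^2}
\]
for $\phi$ of frequency $\sim M$. The remaining bounds follow from this estimate, \eqref{str} and their duals by the Christ--Kiselev lemma \cite{CK}. It applies because in each remaining case the source has a smaller time exponent than the solution.
\end{proof}

\subsection{Long Times and Deep Sources}

\begin{lemma}\label{Ltwo}
Let $T=\rho\lambda$ with $\rho\ge1$, and put $I_j=[jT,(j+1)T)$ and $I_j^*=[jT,(j+5)T)$. If $F$ is supported in a $J$-strip, then
\[
\Big(\sum_j\|\one_{I_j^*}K(F\one_{I_j})\|_{L^2(\Sigma)}^2\Big)^{1/2}\lesssim(\log J)\min\big(\rho[F]_2,\ \rho^{1/2}[F]_*\big).
\]
The bound by $\rho(\log J)[F]_2$ also holds for $K_0$, and hence for $K_1$.
\end{lemma}

\begin{proof}
We begin with a monotonicity property. Suppose that $g$ vanishes in the remote past and solves the free equation with mass $m\in\{0,1\}$ for $0\le d\le D/2$. Then the integral of $|g|^2$ over the part $t\le t_1$ of the cone of depth $d$ is nondecreasing in $d\in[0,D/2]$.

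To see this, take $g$ real and expand it in spherical harmonics about the axis of $\Sigma$. The coefficients $\phi=rg_l$ satisfy $\phi_{tt}-\phi_{rr}+W\phi=0$ with $W=m^2+l(l+1)/r^2$. Put $\phi_+=\phi_t+\phi_r$. If $W>0$, then
\[
(\partial_t-\partial_r)(W^{-1}\phi_+^2)+(\partial_t+\partial_r)\phi^2=-(W^{-1})'\phi_+^2\le0 .
\]
Integrate between two of the cones. The flux density on the cones is $2\phi^2$, and the outward fluxes through $t=t_1$ and $r=0$ are nonnegative. This proves the property. If $W=0$, then $\phi_+=0$ and the same argument applies to $(\partial_t+\partial_r)\phi^2=0$.

Let $F'=F_D\one_{I_j}$ and $g=KF'$. Averaging over the depth gives, for $D\ge2/\lambda$,
\begin{equation}\label{mono}
\|\one_{I_j^*}g\|_{L^2(\Sigma)}^2\lesssim\frac T{LD}\sup_t\|g(t)\|_{L^2_x}^2 .
\end{equation}
For $D=1/\lambda$, Sobolev's inequality in $t$ gives \eqref{mono} with an extra term involving $\lambda^{-1}g_t$. That term has the same form as $g$, with $p'$ in place of $p$.

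Now $g=\lambda^{-1}\partial_tGH$ with $H=(p_1)_\lambda*_tF'$. The energy identity gives
\[
\|g(t)\|_{L^2_x}^2\lesssim\lambda^{-2}\|H\|_{L^1_tL^2_x}^2\lesssim\lambda^{-2}T\|F'\|_2^2
\]
for either mass. By \eqref{i1} and Lemma \ref{Lker}, it also gives
\[
\|g(t)\|_{L^2_x}^2\lesssim\lambda^{-1}\int|H||g|\,dz\lesssim\lambda^{-1}\big([F]_{4/3}^{2/3}\|F'\|_{4/3}^{4/3}+[F]_1\|F'\|_1\big).
\]
Both bounds are additive in $j$. By \eqref{blocks}, the sum of \eqref{mono} over $j$ is at most $Cb_D\min(\rho^2[F]_2^2,\rho[F]_*^2)$. Take square roots and sum over $D$.
\end{proof}

The factor $\log J$ prevents the use of these estimates for sources of unlimited depth. However, waves from deep sources oscillate along $\Sigma$. Fix $\varphi\in C_c^\infty(\R^3)$ with integral one and support in the unit ball, and put $\varphi_\ell=\ell^{-3}\varphi(\cdot/\ell)$.

\begin{lemma}\label{Ldeep}
Let $|R^ja^{(j)}(R)|\le1$ for $j\le2$, and let $g=(a(|x|)K_0)*F$. There are a function $H$ and a number $Y$ such that
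\[
|\varphi_\ell*g_\Sigma|\le H+Y/\ell\quad\text{for all }\ell>0,\qquad
\|H\|_{L^4(\Sigma)}+Y\lesssim\big[\jb{\lambda d}^{-1/8}F\big]_{4/3}.
\]
\end{lemma}

\begin{proof}
By scaling it suffices to treat $\lambda=L=1$, with the vertex at the origin. The general case gains factors $n^{-1/2}$ and $n^{-3/4}$. We have
\[
g_\Sigma(x)=\int\frac{a(R)p(\phi)}{4\pi R}F(z')\,dz',\qquad\phi=-t'-r-R,\quad r=|x|,\quad R=|x-x'| .
\]
Let $d$ be the depth of $z'$, and put $m=\min(r,R)$ and $\vartheta=|\nabla_x\phi|$. Then $r+R-|x'|=d-\phi$. Hence, for $0\le\phi\le1$ and $d\ge2$,
\[
\vartheta^2=\frac{(r+R)^2-|x'|^2}{rR}\sim\frac dm .
\]
With $Z=\vartheta^{-2}\nabla\phi$ we have $p(\phi)=(Z\cdot\nabla)^2p_2(\phi)$. Insert a smooth cutoff to $\ell\vartheta\gtrsim1$ and integrate by parts twice in $x$. A derivative of $\varphi_\ell$ costs $1/\ell$. A derivative of $Z$, of the cutoff or of $a(R)/R$ costs $C/(m\vartheta)$. Each integration therefore gains $(\ell\vartheta)^{-1}+d^{-1}$. It follows that $|\varphi_\ell*g_\Sigma|$ is bounded by a constant times the average, over $x$ in a ball of radius $\ell$, of
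\[
\int_{0\le\phi\le1}\big(\jb d^{-2}+\one_{d\ge2}\jb{\ell\vartheta}^{-2}\big)\frac{|F(z')|}R\,dz' .
\]
The first term is $4\pi\int_0^1G_0(\jb d^{-2}|F|)(-|x|-s,x)\,ds$. By \eqref{str}, its $L^4$ norm is at most $C\|\jb d^{-2}F\|_{4/3}\lesssim[\jb d^{-1/8}F]_{4/3}$. Let $H$ be a suitable multiple of its maximal function.

In the second term fix $x$ and $\phi$, so that $z'$ ranges over a backward cone. There $dx'=2\pi R^2\,dR\,\vartheta\,d\vartheta$ after integration in the azimuthal angle, and $2\le d\lesssim R\vartheta^2$. By H\"older's inequality the term is at most $C[\jb d^{-1/8}F]_{4/3}$ times
\[
\Big(\int_0^2\int_{R\gtrsim\vartheta^{-2}}(R\vartheta^2)^{1/2}R^{-2}\jb{\ell\vartheta}^{-8}\,dR\,\vartheta\,d\vartheta\Big)^{1/4}\lesssim\frac1\ell .\qedhere
\]
\end{proof}

\subsection{Estimates from Cones to Cones}
The following is the central linear estimate. Its point is that $[g]_\circ$ is bounded with no loss in $n$ or $L$.

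\begin{proposition}\label{Plin}
Let $n\ge10$ be an integer. Let $F\in L^{4/3}$ have spectrum in $\lambda/2\le|\tau|\le2\lambda$, with $[F]_*\le1$. If $g=GF+b$ is smooth and $[g]_\nabla\le n$, then
\[
[g]_\circ+n^{-2}[g]_4\lesssim X:=[F]_*+[b]_4+e^{-n}[F]_*^{1/2}.
\]
\end{proposition}

\begin{proof}
Fix $\Sigma$ and put $\rho_0=2^{10n}$ and $J=2^{400n}$. Split $F=F^{\rm n}+F^{\rm d}$ with $F^{\rm n}=F\one_{|d|\le J/\lambda}$, and recall that $GF=\tilde PKF$. Call a function on $\Sigma$ \emph{admissible} if it can be written in each of the two forms
\[
O_{L^4}(X)+O_{L^\infty}(X/n),\qquad O_{L^4}(n^2X)+O_{L^\infty}(n^{-1}2^{-5n}[F]_1).
\]
This property is preserved by $\mathcal M$ and by pointwise domination, and $b$ has it.

Since $\log J\lesssim n$, \eqref{i2} and Lemma \ref{Lker} put $KF^{\rm n}$ in the first form. For the second form, let $\rho\le\rho_0$ be dyadic, let $T=\rho\lambda$, and define
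\[
g_\rho(t)=K\big(F^{\rm n}\one_{t'<T(\lfloor t/T\rfloor-1)}\big)(t).
\]
Lemma \ref{Lker} gives $|g_\rho|\lesssim n^{-1}\rho^{-1/2}[F]_1$. Lemma \ref{Ltwo} gives $\|g_\rho-g_{2\rho}\|_{L^2(\Sigma)}\lesssim n\rho^{1/2}[F]_*$. Hence $\|g_\rho-g_{2\rho}\|_{L^4(\Sigma)}\lesssim n[F]_*$. The function $KF^{\rm n}-g_1$ obeys the same $L^4$ bound, since it equals $K_0F^{\rm n}+O([F]_1)$ and has $L^2(\Sigma)$ norm $O(n[F]_*)$. Summing these $O(n)$ terms gives the second form, with bounded part $g_{\rho_0}$. The bounds are uniform over time translates of $\Sigma$, so $\tilde PKF^{\rm n}$ is admissible.

For $F^{\rm d}$, cut the kernel $\tilde PK$ with $\chi(|x|/(\rho_0\lambda))$, where $\chi$ is a smooth cutoff equal to $1$ on $[-1,1]$. The outer part gives an admissible function by Lemma \ref{Lker}. For $|\tau|>1$, the Fourier transform of $G$ in time is that of $G_0$ multiplied by $e^{i|x|\mu(\tau)}$, where $\mu(\tau)=\tau-\tau\sqrt{1-\tau^{-2}}$. So the inner part of the kernel is
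\[
\int a_s(|x|)K_0(t-s/\lambda,x)\,ds,\qquad
a_s(R)=\frac1{2\pi}\chi\Big(\frac R{\rho_0\lambda}\Big)\int e^{is\sigma+iR\mu(\lambda\sigma)}\frac{\psi(\sigma)}{\hat p(\sigma)}\,d\sigma .
\]
On the support of $\psi$, the function $\mu(\lambda\sigma)$ and its $\sigma$-derivatives are $O(1/\lambda)$. Thus $|R^ja_s^{(j)}|\lesssim\rho_0^4\jb s^{-2}$ for $j\le2$. On the support of $F^{\rm d}$ we have $\jb{\lambda d-s}^{-1/8}\lesssim\jb s^{1/8}J^{-1/8}$. Integrate Lemma \ref{Ldeep} in $s$ and collect the pieces. We obtain
\[
|\varphi_\ell*g_\Sigma|\le H+Y/\ell,\qquad H\text{ admissible},\qquad Y\lesssim\rho_0^4J^{-1/8}[F]_*=2^{-10n}[F]_* .
\]
On the other hand, $|g_\Sigma-\varphi_\ell*g_\Sigma|\lesssim\ell\,\mathcal M(\nabla g_\Sigma)$. Optimizing in $\ell$ at each point, as in Hedberg's argument \cite{H}, gives
\[
|g_\Sigma|\lesssim H+\big(Y\mathcal M(\nabla g_\Sigma)\big)^{1/2}.
\]
The last term has $L^4$ norm at most $C(Yn)^{1/2}\lesssim X$, so $g_\Sigma$ is admissible.

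The second form and the bound $[g]_2\le n$ now give
\[
\|g\|_{L^4(\Sigma)}\lesssim n^2X+(2^{-5n}[F]_1)^{1/2}\lesssim n^2X .
\]
By the first form, the part of $g$ where $|g|>CX/n$ is $O(X)$ in $L^4$. The remaining part has $L^{12}$ norm at most $C(n^2X)^{1/3}(X/n)^{2/3}=CX$.
\end{proof}

It will also be necessary to isolate the part of a wave that lies near the mass shell. Let $N\ge\lambda/3$ be large, and put $\Lambda=\log N$ and $T=\Lambda^3\lambda$. Choose a Gevrey cutoff $\chi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, such that the Fourier transform of $\chi'\one_{t>0}$ is $O(e^{-|\tau|^{1/2}})$. Define
\[
G'=\tilde P\big(\chi(t/T)K\big),\qquad G''=\tilde PK-G' .
\]
Let $B$ be the multiplier with symbol $\beta(\tau^2-|\xi|^2)$, where $\beta$ is smooth, equal to $1$ on $[\frac34,\frac54]$ and supported in $[\frac12,\frac32]$.

\begin{lemma}\label{Lshell}
One has $[G'F]_2+[G'F]_4\lesssim\Lambda^4[F]_{4/3}$. If $F$ has spectrum in $|\zeta|\le2N$, then for every $m$,
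\[
[(1-B)G''F]_2+[(1-B)G''F]_4\le C_mN^{-m}\|F\|_{4/3}.
\]
\end{lemma}

\begin{proof}
Only sources with $0\le d\le4T$ reach $\Sigma$ through $\chi(t/T)K$, so $F$ may be restricted to a strip with $\log J\lesssim\Lambda$. Expanding $\chi((t-t')/T)$ as a Fourier integral only modulates $F$, so the earlier lemmas apply.

Split $F$ at the height $[F]_{4/3}$. The large part has $[\cdot]_*$ norm $O([F]_{4/3})$, and the small part has $[\cdot]_2$ norm $O([F]_{4/3})$. Lemma \ref{Ltwo} then gives the $L^2$ bound. The $L^4$ bound for $\chi K_0$ is \eqref{i2}. The $L^4$ bound for $\chi K_1$ follows from Lemmas \ref{Lker} and \ref{Ltwo} by the three lines argument of Lemma \ref{Lint}.

For $t\ge T$, the spatial Fourier transform of $K$ is $\sum_\pm c_\pm(\xi)e^{\pm it\omega}$ with bounded $c_\pm$. On the support of the symbol of $(1-B)\tilde P$ we have $|\tau\pm\omega|\gtrsim1/\lambda$. One integration by parts in $t$ therefore bounds the symbol of $(1-B)G''$ by $C\lambda\exp(-c\Lambda^{3/2})$. Plancherel's theorem and Bernstein's inequality finish the proof.
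\end{proof}

\section{Exponential Decay in Frequency}\label{s4}

Let $\pi_k$, for $k=(k^0,k')\in\mathbb Z\times\mathbb Z^3$, be the multipliers with symbols $\pi(\zeta/L-k)$. Here $\pi\in C_c^\infty((-1,1)^4)$ is chosen so that $\sum\pi_k=1$. Write $U_k=\pi_kU$. For these indices we use the norm $|k|=\max(|k^0|,|k'|/2)$. An index is \emph{low} if $|k|<10$. Any other index is \emph{hyperbolic} if $|k|=|k^0|$, and \emph{elliptic} otherwise.

\begin{proposition}\label{Pdecay}
There is an absolute $\eta>0$ with the following property. Let $A\ge1$, let $N\ge N_0(A)$, and let $1\le N/L\le A\Lambda\log\Lambda$, where $\Lambda=\log N$. Let $U\in L^4(\R^4)$ depend continuously on a parameter $\alpha\in[0,\alpha_0]$, with $U=0$ at $\alpha=0$. Suppose that, for each $\alpha$, $U$ has spectrum in $|\zeta|\le2N$, $\|U\|_4\le N^A$, and
\begin{gather*}
[U_k]_\nabla\le\eta\jb k\quad\text{for all }k,\qquad[U_k]_4\le\eta^2\quad\text{for low }k,\\
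U_k=GF_k,\quad F_k=-\pi_kP_N(U^3),\quad\text{for all other }k .
\end{gather*}
Then $[U_k]_4\le\jb k^2e^{-\kappa|k|}$ for all $k$, where $\kappa=10^{-4}/\log\Lambda$.
\end{proposition}

\begin{proof}
Only indices with $|k|\le\Lambda^2$ occur. For hyperbolic $k$, take $n=|k|$ in Section \ref{s3} and put $U_k''=BG''F_k$. For elliptic $k$ put $U_k''=0$. In both cases let $U_k'=U_k-U_k''$. Set
\[
H=100\log\Lambda,\qquad h(k)=\min\big(|k|^{1/2},H\big)+\kappa|k|,
\]
so that $\kappa H=\frac1{100}$. Consider the inequalities
\begin{equation}\label{boot}
[U_k]_\circ\le\eta e^{-h(k)},\qquad[U_k]_4\le\eta\jb k^2e^{-h(k)},\qquad[U_k']_2+[U_k']_4\le\eta\Lambda^4e^{-h(k)},
\end{equation}
the last being imposed only for $|k|\ge10$. The left sides are finitely many continuous functions of $\alpha$, and they vanish at $\alpha=0$. It suffices to show that \eqref{boot} implies itself with an extra factor $\frac12$. For low $k$ this follows from the hypothesis if $\eta$ is small.

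\emph{The cubic term.} We claim that, for $|k|\ge10$, there is a splitting $F_k=F_k^a+F_k^b$ with
\begin{equation}\label{claim}
[F_k^a]_*+\Lambda^4[F_k^b]_{4/3}\lesssim\eta^3e^{-h(k)} .
\end{equation}
Both terms will be images under $\pi_kP_N$ of functions of $L^{4/3}$ norm at most $N^{C(A)}$. Moreover $BF_k^b=0$ if $k$ is hyperbolic.

Expand $U^3$ into products $\Pi=U_{k_1}U_{k_2}U_{k_3}$ with $|k_1|\ge|k_2|\ge|k_3|$, and write $h_i=h(k_i)$. Only triples with $k-k_1-k_2-k_3=O(1)$ contribute to $F_k$. By \eqref{boot} and the hypothesis, $U_{k_3}$ is $O(\eta\jb{k_3}^2)$ in both $[\cdot]_2$ and $[\cdot]_4$. Interpolation gives $[U_{k_2}]_{12/5}\le\eta\jb{k_2}^2e^{-h_2/3}$. H\"older's inequality with the exponents $(4,4,r)$ and $(12,\frac{12}5,r)$, for $r=2,4$, yields
\begin{equation}\label{tri}
[\Pi]_*\lesssim\eta^3\jb{k_2}^4e^{-h_1-h_2/3},\qquad[\Pi]_*\lesssim\eta^3\jb{k_1}^6e^{-h_1-h_2}.
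\end{equation}

Suppose first that $|k_2|\le H^2$, so that $2\kappa|k_2|\le|k_2|^{1/2}/50$. Since $|k|\le|k_1|+2|k_2|+C$, concavity gives
\[
h(k)\le h_1+\big(\sqrt3-1+\tfrac1{50}\big)|k_2|^{1/2}+C .
\]
If $|k_1|\ge100|k_2|$, the number $\sqrt3-1$ may be replaced by $\frac1{10}$. Use the first bound in \eqref{tri} in that case, and the second bound otherwise. Either way,
\[
[\Pi]_*\lesssim\eta^3e^{-h(k)}\jb{k_2}^6\exp\big(-|k_2|^{1/2}/5\big).
\]
This is summable over the triples, and these terms are put in $F_k^a$.

Now suppose that $|k_2|>H^2$. There are $O(\Lambda^{16})$ such triples. If $|k|\le|k_1|+|k_2|+20$, then $h(k)\le h_1+h_2-H+C$. The second bound in \eqref{tri} gives $[\Pi]_*\lesssim\eta^3\Lambda^{-88}e^{-h(k)}$, and the term is put in $F_k^a$. In all cases $h(k)\le h_1+h_2+h_3-H+C$. So for elliptic $k$ the remaining terms satisfy $[\Pi]_{4/3}\lesssim\eta^3\Lambda^{-88}e^{-h(k)}$, and they are put in $F_k^b$.

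It remains to treat hyperbolic $k$ with $|k|>|k_1|+|k_2|+20$. Then no $k_i$ is low, and $k_1^0,k_2^0,k_3^0$ have the same sign. Let $\Pi''=U''_{k_1}U''_{k_2}U''_{k_3}$. Each term of $\Pi-\Pi''$ has a factor $U'_{k_i}$, which may be placed in $L^2$ or in $L^4$. Thus \eqref{boot} gives
\[
[\Pi-\Pi'']_*+[\Pi'']_{4/3}\lesssim\eta^3\Lambda^{12}e^{-h_1-h_2-h_3}\lesssim\eta^3\Lambda^{-88}e^{-h(k)} .
\]
The spectra of the factors of $\Pi''$ lie in a single component of $\{\tau^2-|\xi|^2\ge\frac12\}$. By the reversed triangle inequality, $\tau^2-|\xi|^2\ge\frac92$ on the spectrum of $\Pi''$, so $B\Pi''=0$. (This is the absence of resonance familiar from the normal forms of Shatah \cite{Sh}.) Put $\Pi''$ in $F_k^b$ and $\Pi-\Pi''$ in $F_k^a$. The kernels of $G'$ and $BP_{2N}$ have mass at most $N^C$, so $\|U''_{k_i}\|_4\le N^{C(A)}$. The claim is proved.

\emph{Closing the estimates.} If $k$ is elliptic, $G$ acts on $F_k$ through a kernel $O(L^2\jb{Lz}^{-10})$. Hence $[U_k]_{4/3}\lesssim L^{-2}[F_k]_{4/3}$ and $\|U_k\|_\infty\lesssim L[F_k]_{4/3}$. Interpolating, $[U_k]_2+[U_k]_4\lesssim\eta^3e^{-h(k)}$.

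If $k$ is hyperbolic, then
\[
U_k'=G'F_k+(1-B)G''F_k,\qquad b:=GF_k^b=G'F_k^b+(1-B)G''F_k^b .
\]
Since $e^{-h(k)}\ge N^{-C(A)}$, Lemma \ref{Lshell} and \eqref{claim} give, for large $N$,
\[
[U_k']_2+[U_k']_4\lesssim\eta^3\Lambda^4e^{-h(k)},\qquad[b]_4\lesssim\eta^3e^{-h(k)} .
\]
Proposition \ref{Plin}, applied to $U_k=GF_k^a+b$, gives $[U_k]_\circ+|k|^{-2}[U_k]_4\lesssim\eta^{3/2}e^{-h(k)}$. For small $\eta$, all of \eqref{boot} is improved by a factor $\frac12$.
\end{proof}

\section{Global Theory in $H^{1/2}\times H^{-1/2}$}\label{s5}

\subsection{Choice of Parameters}
Let $f\in L^1_tH^{-1/2}_x$ be real, and put
\[
c_M=M^{-1/2}\|\Delta_Mf\|_{L^1_tL^2_x},\qquad\tilde c_N=\sum_M\min(M/N,N/M)^{1/20}c_M .
\]
By Minkowski's and Young's inequalities, both sequences have $\ell^2$ norm $O(\|f\|_{L^1_tH^{-1/2}_x})$. Since $\sum_j(j\log j)^{-1}$ diverges,
\begin{equation}\label{gain}
\liminf_{N\to\infty}\ \tilde c_N^{\,2}\,\log N\,\log\log N=0 .
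\end{equation}

Let $C_0$ be a large absolute constant, fixed by Lemma \ref{Lmor} below. Take $\delta>0$ small compared with $\eta^2$, and $A$ large compared with $C_0$. For large dyadic $N$, define a dyadic $L$ and numbers $E$ and $\varepsilon$ by
\[
\tfrac12A\Lambda\log\Lambda<N/L\le A\Lambda\log\Lambda,\qquad E=\delta^4L,\qquad\varepsilon=E/N .
\]
Thus $\gamma_L=\delta$. Put $\|g\|_S=\|g\|_4+\|g\|_\W$. By \eqref{gain}, \eqref{inh} and Lemma \ref{Lglob}, there are arbitrarily large $N$ for which
\begin{equation}\label{choice}
\tilde c_N<\delta\sqrt\varepsilon,\qquad\|Q_LGf\|_S+\|Q_NGf\|_S<\delta^2 .
\end{equation}
The first inequality implies
\begin{equation}\label{data}
\|P_Nf\|_{L^1_tL^2_x}\le\delta\sqrt E,\qquad c_M\le\beta_M:=\varepsilon^{2/5}(M/N)^{1/20}\quad(M\ge L).
\end{equation}

\begin{proposition}\label{Pmain}
If $N$ is larger than an absolute constant and the real function $f\in C_c^\infty$ satisfies \eqref{choice}, then the solution of \eqref{forced} obeys $\|u\|_4\le N^{C_0}$.
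\end{proposition}

The proof occupies the next three subsections. Replace $f$ by $\alpha f$ with $0\le\alpha\le1$, which preserves \eqref{choice}, and suppress $\alpha$ in the notation. Let $v=P_Nu$ and
\[
e=\tfrac12\big(v_t^2+|\nabla v|^2+v^2\big)+\tfrac14v^4 .
\]
Let $\Phi(\Gamma)$ be the energy flux of $v$ through a surface $\Gamma$. It equals $\int e\,dx$ if $\Gamma$ is a time slice, and $\int(\frac12|\nabla(v_\Gamma)|^2+\frac12v^2+\frac14v^4)\,dx$ if $\Gamma$ is a forward or backward cone. With the supremum over these surfaces, consider the inequalities
\begin{equation}\label{B}
\sup\Phi(\Gamma)\le E/4,\qquad\|Q_Nu\|_S\le\delta,\qquad\|u\|_4\le N^{C_0}.
\end{equation}
By stability, $u^3$ is continuous in $L^{4/3}$ as a function of $\alpha$. Lemma \ref{Lglob} and the linear energy identity then show that the left sides are continuous, and they vanish at $\alpha=0$. It suffices to assume \eqref{B} on an interval $[0,\alpha_0]$ and to prove that the inequalities are strict there. Note that \eqref{B} gives $v\in\W$.

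\subsection{The Splitting}
Suppose that $|V|\lesssim v^2+V_0$ with $\|V_0\|_2\lesssim\delta^2$. Summing Lemma \ref{Lglob} over dyadic frequencies, and using \eqref{inh}, we get
\begin{equation}\label{pert}
\|Q_MG(Vw)\|_S\lesssim\delta\|w\|_S,\qquad\|Q_MGF\|_S\lesssim\|F\|_{4/3}\qquad(M\ge L).
\end{equation}
Therefore the equation
\[
w=Q_Nu+(P_N-P_L)G\big(f-u^3+(u-w)^3\big)
\]
is solved by contraction in the ball $\|w\|_S\le2\delta$, and $w$ is continuous in $\alpha$. Put $U=u-w$ and $V=u^2+uU+U^2$. Then $u^3-U^3=Vw$, the function $V$ is of the type just considered, and
\begin{equation}\label{U}
U=P_Lu-(P_N-P_L)G(U^3)=v-(P_N-P_L)G(f-Vw).
\end{equation}

\begin{lemma}\label{Lhigh}
One has $\|Q_Nu\|_S\lesssim\delta^2$ and $\|Q_{N/16}u\|_S\lesssim\delta$. Moreover, $\|\Delta_Mu\|_{(M)}\lesssim\beta_M$ for $M\ge2^{-10}N$.
\end{lemma}

\begin{proof}
We check the hypotheses of Proposition \ref{Pdecay}. The first form of \eqref{U} gives the spectrum and the equation for $U_k$. Also $\|U\|_4\le N^{C_0}+1$. Bernstein's inequality in time gives $[U_k]_4\lesssim[v]_4+\|U-v\|_4\lesssim\delta$.

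To bound $[U_k]_\nabla$, use the second form of \eqref{U}. By \eqref{B}, \eqref{data} and the energy inequality, $v$ and $f$ contribute $O((E/L)^{1/2})$. Let $F=\pi_k(P_N-P_L)(Vw)$ and $g=GF$. The energy identity in a backward cone and \eqref{pert} give
\[
L[g]_\nabla^2\lesssim\int|g_t||F|\,dz\lesssim\|g_t\|_S\|w\|_S\lesssim\jb kL\delta^2 .
\]
Thus $[U_k]_\nabla\lesssim\delta\jb k^{1/2}$, and Proposition \ref{Pdecay} applies.

Since $\|U_k\|_\infty\lesssim L[U_k]_4$ and $\kappa N/L\gtrsim A\Lambda$, we get $\|Q_{2^{-20}N}U\|_\infty\le N^{2-cA}$. By \eqref{inh} and \eqref{U}, $\|U\|_{10/3}\lesssim N^{3C_0}$. Interpolate between these two bounds. If $A$ is large enough, it follows that
\begin{equation}\label{tiny}
\|Q_M(U^3)\|_{4/3}\lesssim\|Q_{2^{-20}N}U\|_4\|U\|_4^2\le N^{-1}\qquad(M\ge2^{-15}N).
\end{equation}
Next observe that
\[
Q_Nu=Q_NG(f-Vw-U^3),\qquad w=Q_LG(f-Vw)-Q_NG(U^3).
\]
The first identity, with \eqref{choice}, \eqref{pert} and \eqref{tiny}, gives $\|Q_Nu\|_S\lesssim\delta^2$. The second, with Lemma \ref{Lglob}, gives for $M\ge L$
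\[
\|\Delta_Mw\|_{(M)}\lesssim c_M+N^{-1}+\gamma_M\|w\|_\W+\delta^2\big(\|P_Mw\|_4+M^{1/6}\|Q_Mw\|_{L^6_tL^3_x}\big).
\]
Let $Z=\sup_{M\ge L}\beta_M^{-1}\|\Delta_Mw\|_{(M)}$, which is finite because $Vw\in L^{4/3}$. Since $w=\sum_{M\ge L}\Delta_Mw$, summing geometric series shows that the right side is $O((1+\delta^2Z)\beta_M)$. Hence $Z\lesssim1$.

Finally, \eqref{U} and \eqref{tiny} give $\|\Delta_MU\|_{(M)}\lesssim N^{-1}$ for $M\ge2^{-10}N$, and $\Delta_MU=0$ for $M>4N$. The remaining assertions follow from $u=U+w$.
\end{proof}

\subsection{The Energy Flux}
The function $v$ solves
\[
v_{tt}-\Delta v+v+v^3=r,\qquad r=P_Nf-\mathcal E,\qquad\mathcal E=P_N(u^3)-v^3 .
\]
Fix a function $\theta\sim\jb z^{-10}$ with integral one and spectrum in the unit ball, whose derivatives are $O(\jb z^{-10})$. One may take a multiple of the convolution of $\jb z^{-10}$ with a nonnegative, band-limited Schwartz function. Put $\theta_R=R^{-4}\theta(\cdot/R)$.

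\begin{lemma}\label{Lflux}
Let $R\ge2^{10}/N$, and let $\partial v$ be $v$ or one of its first derivatives. Then $\|\theta_R*(r\,\partial v)\|_1\lesssim\delta E$. Consequently $\sup\Phi(\Gamma)\lesssim\delta E$.
\end{lemma}

\begin{proof}
By \eqref{data}, the term $P_Nf$ contributes $O(\delta E)$. With $u_0=P_{N/16}u$,
\begin{equation}\label{err}
\mathcal E=P_N(u^3-u_0^3)-(v^3-u_0^3).
\end{equation}
So $\mathcal E\,\partial v$ is an average of products of four translated factors, one of which has spectrum in $|\zeta|\ge N/16$. Decompose each factor by $P_{2^{-10}N}+\sum_{M>2^{-10}N}\Delta_M$. Convolution with $\theta_R$ annihilates a product unless its two highest frequencies are within a factor $32$ of each other. In that case both exceed $2^{-10}N$. Denote their size by $M$, and sum over the two lower frequencies.

For $M'\le M$, write $P_{M'}u=P_{M'}v+P_{M'}Q_Nu$. By Lemma \ref{Lhigh}, uniformly over translations of the factors,
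\[
\|\Delta_Mu\cdot P_{M'}v\|_2\lesssim\gamma_M\beta_M,\qquad\|\Delta_Mu\cdot P_{M'}u\|_2\lesssim\gamma_M\beta_M+\beta_M^2 .
\]
The derivative costs $O(N)$. If $\partial v$ is one of the two lower factors, the first bound applies to one pair. Otherwise $M\sim N$, and the two bounds are comparable. The total is therefore at most
\[
CN\sum_{M>2^{-10}N}\gamma_M\beta_M(\gamma_M\beta_M+\beta_M^2)\lesssim N\varepsilon^{13/10}\le\delta E .
\]

The energy identity bounds $\Phi(\Gamma)$ by the integral of $rv_t$ over the past of $\Gamma$. Averaging over translates, with $R=2^{10}/N$, gives
\[
\int\theta_R(z)\Phi(\Gamma-z)\,dz\le\|\theta_R*(rv_t)\|_1\lesssim\delta E .
\]
Now $v=P_{2N}v$, and the kernel of $P_{2N}$ is $O(\theta_R)$. By Jensen's inequality, $\Phi(\Gamma)$ is at most a constant times this average.
\end{proof}

\subsection{A Polynomial Space-Time Bound}
The next proof uses an interaction functional of the kind introduced in \cite{CKSTT}. It is applied to the averaged stress-energy tensor, which is almost positive (compare Serre \cite{Se}). The use of long quiet intervals goes back to \cite{MS}.

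\begin{lemma}\label{Lmor}
One has $\|v\|_4\le N^C$, with $C$ independent of $C_0$ and $A$.
\end{lemma}

\begin{proof}
Put $\mathbf j=-v_t\nabla v$, $\mathfrak l=v_t^2-e$ and $\mathsf T=\nabla v\otimes\nabla v+\mathfrak l\,\mathrm{Id}$. Then
\[
e_t+\operatorname{div}\mathbf j=rv_t,\qquad\mathbf j_t+\operatorname{div}\mathsf T=-r\nabla v,\qquad
\mathfrak l=\tfrac14v^4+\tfrac14(\partial_t^2-\Delta)(v^2)-\tfrac12rv .
\]
Let a bar denote convolution with $\theta_R$, where $R\ge1$. Write $\bar{\mathfrak l}=\frac14\overline{v^4}+\sigma$. By Lemma \ref{Lflux}, $\|\sigma\|_{L^1(I\times\R^3)}\lesssim N(1+|I|R^{-2})$ for every interval $I$. We may assume $v\not\equiv0$, so that $\bar e>0$. Put $\mathbf c=\bar{\mathbf j}/\bar e$ and $\Theta=\bar{\mathsf T}-\bar e\,\mathbf c\otimes\mathbf c$. With $a(x)=(R^2+|x|^2)^{1/2}$, define
\[
\mathcal I(t)=\iint\bar e(x)\,\bar{\mathbf j}(y)\cdot\nabla a(y-x)\,dx\,dy=O(N^2).
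\]
Up to a term that is $O(N^2)$ in $L^1(dt)$,
\[
\mathcal I'=\iint\bar e(x)\,\nabla^2a(y-x):\Big(\Theta(y)+\tfrac12\bar e(y)\big(\mathbf c(x)-\mathbf c(y)\big)^{\otimes2}\Big)\,dx\,dy .
\]
The second term is nonnegative. For a unit vector $\nu$, the Cauchy--Schwarz inequality and the identity $v_t^2=e+\mathfrak l$ give
\[
\Theta(\nu,\nu)\ge\bar{\mathfrak l}\,\Big(1-\overline{(\partial_\nu v)^2}\big/\bar e\Big).
\]
Also $|\nabla v|^2\le e-\mathfrak l$, and $\nabla^2a$ has the eigenvalues $1/a$, $1/a$ and $R^2/a^3$. Hence $\nabla^2a:\Theta\ge\bar{\mathfrak l}/a$ where $\bar{\mathfrak l}\ge0$, and $\nabla^2a:\Theta\ge3\bar{\mathfrak l}/a$ elsewhere. In both cases $\nabla^2a:\Theta\ge(\frac14\overline{v^4}-3|\sigma|)/a$. As $e\ge v^4/4$, we conclude that
\begin{equation}\label{im}
\int_I\iint\frac{\overline{v^4}(x)\,\overline{v^4}(y)}{a(x-y)}\,dx\,dy\,dt\lesssim N^2\big(1+|I|R^{-3}\big).
\end{equation}

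Let $m(t)=\|v(t)\|_{L^8_x}\le N^C$ and $m_0(t)=\|Gr(t)\|_{L^8_x}$. Both are in $L^{8/3}(\R)$ by \eqref{disp}. Since $v=Gr-Gv^3$ and $\|v^3\|_{L^{8/7}_x}\le m^{5/3}\|v\|_{L^2_x}^{4/3}$,
\begin{equation}\label{volt}
m(t)\le m_0(t)+N^{C_1}\int_0^\infty\jb s^{-9/8}m(t-s)^{5/3}\,ds .
\end{equation}
Choose $\mu=N^{-C}$ such that $N^{C_1}\mu^{2/3}\int_0^\infty\jb s^{-9/8}ds\le\frac14$. Then choose $D=N^C$ such that the range $s\ge D$ contributes at most $\mu/4$ to \eqref{volt}. Divide the compact set $\mathcal B=\{m\ge\mu\}$ into clusters by cutting it at every gap longer than $D$.

At the first point of each cluster, \eqref{volt} forces $m_0\ge\mu/2$. These points are separated, and $Gr$ has spectrum in $|\zeta|\le6N$. So there are at most $N^C\|m_0\|_{L^{8/3}}^{8/3}$ clusters.

A cluster of length $T\ge1$ contains at least $cT/D$ times separated by $1$. At each of them, $\|v(t)\|_{L^\infty_x}\ge N^{-C}$, by interpolation with $L^2_x$. The first derivatives of $v$ are at most $N^C$. Hence $\overline{v^4}\ge N^{-C}R^{-4}\sum_j\one_{|z-z_j|\le R}$ for suitable points $z_j$ at those times. Apply \eqref{im} on the $R$-neighbourhood of the smallest interval containing the cluster, with $R=T^{1/3}$, and keep only the diagonal terms. This gives $N^{-C}TR^{-2}\lesssim N^2$, so $T\le N^C$. Altogether, $|\mathcal B|\le N^C\|m_0\|_{L^{8/3}}^{8/3}$.

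Taking norms in \eqref{volt}, we now obtain
\[
\|m\|_{L^{8/3}}\le\|m_0\|_{L^{8/3}}+\tfrac14\|m\|_{L^{8/3}}+N^C|\mathcal B|^{3/8},
\]
so $\|m\|_{L^{8/3}}\le N^C\|m_0\|_{L^{8/3}}$. By \eqref{err} and Lemma \ref{Lhigh}, $\|\mathcal E\|_{4/3}\lesssim1+\|v\|_4$. Thus \eqref{disp} gives $\|m_0\|_{L^{8/3}}\le N^C(1+\|v\|_4)$. Interpolating with $L^\infty_tL^2_x$,
\[
\|v\|_4\le N^C\|m\|_{L^{8/3}}^{2/3}\le N^C(1+\|v\|_4)^{2/3},
\]
which proves the lemma.
\end{proof}

Lemmas \ref{Lhigh}, \ref{Lflux} and \ref{Lmor} make all the inequalities in \eqref{B} strict, provided $\delta$ is small and $C_0$ is large. This proves Proposition \ref{Pmain}.

\subsection{Proofs of the Main Results}

\begin{proof}[Proof of Theorem \ref{T3}]
Fix a large $N$ satisfying \eqref{choice}. Take real $f_j\in C_c^\infty$ converging to $f$ in $L^1_tH_x^{-1/2}$. The left sides of \eqref{choice} are continuous seminorms on this space. Hence the corresponding solutions satisfy $\|u_j\|_4\le N^{C_0}$ for large $j$. By stability they converge in $L^4$, and the limit solves \eqref{forced}.
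\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Choose $T>0$ so that $\mathcal S\phi$ is small in $L^4(I\times\R^3)$, where $I=[-T,0]$. Let $0\le\chi(t)\le1$ be smooth, equal to $0$ near $-T$ and to $1$ near $0$. By \eqref{str} and \eqref{inh}, the system
\[
u=\chi\,\mathcal S\phi'-G(\one_Iu^3),\qquad\phi'=\phi+G(\one_Iu^3)[0]
\]
is solved by contraction in a small ball of $L^4(I\times\R^3)$. Then $u[-T]=0$ and $u[0]=\phi$. On $I$, the function $u$ solves the forced equation with
\[
f=\one_I(2\chi'\partial_t+\chi'')\mathcal S\phi'\in L^1_tH^{-1/2}_x .
\]
By uniqueness, the solution given by Theorem \ref{T3} vanishes for $t\le-T$ and agrees with $u$ on $I$. For $t\ge0$ it therefore solves \eqref{kg} with data $\phi$, and it lies in $L^4$. Time reversal handles $t\le0$. Since $u^3\in L^{4/3}$, continuity in $\HH$ and the existence of $\phi_\pm$ follow from \eqref{inh}. Uniqueness and continuous dependence follow from stability.

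For the last assertion, apply stability to $u$ and its translate by $y\in\R^3$. The $\HH$ norms of the differences of $u[t]$ and of $\phi_\pm$ are at most $C(\|u\|_4)\|\phi(\cdot+y)-\phi\|_\HH$. Square these bounds and integrate against $|y|^{-2-2s}\,dy$. This gives boundedness in $H^s\times H^{s-1}$, and dominated convergence gives scattering there.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
A solution has the incoming state $\phi_-$ exactly when $u=\mathcal S\phi_--Gu^3$. For any $\phi_-\in\HH$, this equation is solved by contraction on $(-\infty,-T]$ with $T$ large. Theorem \ref{T1} extends the solution to an element of $L^4(\R^4)$. Stability shows that it is unique, and that $\phi$ and $\phi_-$ depend continuously on each other. The case of $\phi_+$ follows by time reversal.
\end{proof}

\section{Concluding Remarks}\label{s6}

Asymptotic completeness has been established for \eqref{kg} in the whole critical space. The argument has little room to spare. The factor $n^{-1/2}$ in \eqref{i2} pays for the logarithm of the exponentially many depths treated in Proposition \ref{Plin}. The factor $\log\log N$ in \eqref{gain} pays for the small rate $\kappa$ in Proposition \ref{Pdecay}.

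The bound $\|u\|_4\le N^{C_0}$ depends on the frequency profile of the data, through \eqref{choice}. A bound in terms of $\|\phi\|_\HH$ alone is not claimed. The polynomial form of the nonlinearity is essential in Section \ref{s4}, so the proof does not extend as it stands to the non-integer powers considered in \cite{KR}.

\end{document}
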